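\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ad}{ad}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }

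\begin{document}

\title{Singularity categories of complete intersections: A reconstruction theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex complete intersection singularity is determined by its differential graded singularity category, up to Kn\"orrer periodicity in the case of hypersurfaces. There is no hypothesis on the singular locus or on the codimension. This extends theorems of Hua--Keller and Kalck on isolated hypersurface singularities. Their proofs use the Mather--Yau theorem, which fails for non-isolated singularities. We instead transport an unfolding along the equivalence, and use Kontsevich's formality theorem to turn the result into an unfolding of the second singularity.
\end{abstract}

\maketitle

\section{Introduction}

The singularity category $D^b(\operatorname{mod}R)/\Perf(R)$ of a Noetherian ring $R$ goes back to Buchweitz~\cite{Buc} and Orlov~\cite{Orl1}. It is enhanced by a dg quotient, whose idempotent completion we denote by $\cS(R)$. The reconstruction problem asks to what extent $\cS(R)$ determines $R$. Let $S=\C[[x_1,\dots,x_n]]$, with maximal ideal $\m$. Kn\"orrer~\cite{Kno} showed that for $0\neq f\in\m^2$ and $r\geq 0$ the rings
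\[ S/(f)\qquad\text{and}\qquad S[[z_1,\dots,z_{2r}]]/(f+z_1^2+\dots+z_{2r}^2)\]
have equivalent singularity categories. Two rings that are of this form, up to isomorphism and order, will be called \emph{Kn\"orrer equivalent}. We show that for complete intersections there is no other ambiguity.

\para{Isolated hypersurface singularities.} Suppose that $f$ has an isolated singularity. Dyckerhoff~\cite{Dyc} computed the Hochschild cohomology of its $\Z/2$-graded category of matrix factorizations. Hua and Keller~\cite{HK} proved that, in the $\Z$-graded setting, $HH^0$ is the Tjurina algebra $S/(f,\partial_1f,\dots,\partial_nf)$. By the Mather--Yau theorem~\cite{MY}, they deduced that $\cS(S/(f))$ determines $S/(f)$ among isolated hypersurface singularities of the same dimension. Kalck~\cite{Kal} removed the condition on the dimension: a complete local ring with the same dg singularity category is Kn\"orrer equivalent to $S/(f)$. He also pointed out that Kn\"orrer's equivalences were the only known non-trivial ones involving Gorenstein singularities.

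\para{Non-isolated singularities and higher codimension.} For more general singularities the known results are partial. Matsui~\cite{Mat} and Liu--Zeng~\cite{LZ} extract information on the singular locus. Puthenpurakal~\cite{Put} shows that, among Gorenstein rings, the complete intersection property and the codimension are preserved. Efimov~\cite[Theorem 8.1]{Efi} recovers a potential from the $\Z/2$-graded endomorphism algebra of the residue field. This requires a distinguished object, which an equivalence of categories is not assumed to preserve.

The method of Hua--Keller cannot apply in general. Gaffney and Hauser~\cite{GH} observed that if $p$ does not lie in its Jacobian ideal, then
\[ f_s=p(x)+(1+z+s)\,p(y)\]
is a non-trivial family of hypersurface singularities whose Tjurina ideal does not depend on $s\neq -1$. One therefore needs more than the ring $HH^0$.

\para{The reconstruction theorem.} By a \emph{singular complete intersection} we mean a ring $S/(f_1,\dots,f_c)$, where $c\geq1$ and $f_1,\dots,f_c\in\m^2$ is a regular sequence. It need not be reduced, and its singular locus may have any dimension.

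\begin{Theorem}\label{thm:main}
Let $R$ be a singular complete intersection and let $R'$ be any complete local ring. Then $\cS(R)$ and $\cS(R')$ are Morita equivalent if and only if either $R\cong R'$, or $R$ and $R'$ are Kn\"orrer equivalent hypersurface rings.
\end{Theorem}

Only a small part of the category is needed. Let $\cS_0(R)\subset\cS(R)$ be the thick subcategory generated by the residue field $\kk$.

\begin{Theorem}\label{thm:local}
Let $R$ and $R'$ be singular complete intersections such that $\cS_0(R)$ and $\cS_0(R')$ are Morita equivalent. Then $R\cong R'$, or $R$ and $R'$ are Kn\"orrer equivalent hypersurface rings.
\end{Theorem}

\para{Unfoldings and formality.} Write $R=S/(f)$ and $R'=\C[[y]]/(g)$, and consider the unfolding
\[ G_j=g_j(y)+t_{0j}+\textstyle\sum_i t_{ij}y_i .\]
However singular $R'$ is, the relative critical locus of $\sum u_jG_j$ is smooth away from $u=0$. The unfolding defines a Maurer--Cartan element in the Hochschild complex of $\cS_0(R')$, which we carry over to $\cS_0(R)$. Kontsevich's formality theorem~\cite{Kon} converts it into an unfolding $F$ of $f$, together with higher polyvector fields. A dimension count then shows that the higher terms have no effect on the relative Hochschild cohomology in non-negative degrees. Hence $F$ and $G$ have the same critical algebra, with the same Kodaira--Spencer classes. From these data the singularity can be recovered by elementary means.

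Formality was applied to matrix factorizations by Seidel~\cite{Sei}, Efimov~\cite{Efi}, Preygel~\cite{Pre} and Tu~\cite{Tu}. In the last of these papers the formality morphism is twisted by an unfolding of an isolated singularity, and its tangent map is used to compare ring structures; we use the same device. The final step of our argument is modelled on Wirthm\"uller's theorem on discriminants~\cite{Wir} and on the uniqueness of generating families~\cite{Hor}.

\para{Affine schemes.} Theorem~\ref{thm:local} has a global consequence.

\begin{Corollary}\label{cor:affine}
Let $X$ and $Y$ be affine local complete intersections of finite type over $\C$ with Morita equivalent dg singularity categories. Then there is a bijection between their singular closed points under which corresponding completed local rings are isomorphic, or are Kn\"orrer equivalent hypersurface rings.
\end{Corollary}

\begin{proof}
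If an object of $\cS(X)$ has a finite dimensional endomorphism algebra, then $\mathcal O(X)$ acts on it through an Artinian quotient. By the proof of Lemma~\ref{lem:intrinsic}, these objects form the orthogonal sum of the thick subcategories generated by the residue fields of the singular closed points $p$. The summand at $p$ is $\cS_0(\widehat{\mathcal O}_{X,p})$, see~\cite{Orl2}. It is indecomposable, because its $HH^0$ is a local ring by Propositions~\ref{prop:formality} and~\ref{prop:rho} and Lemma~\ref{lem:koszul}. So the equivalence matches up the summands, and Theorem~\ref{thm:local} applies to each pair.
\end{proof}

\para{Organization of the paper.} Section~\ref{sec:model} describes $\cS_0(R)$ by an explicit dg algebra. Section~\ref{sec:formality} compares the Hochschild cochains of this algebra with polyvector fields. Section~\ref{sec:unfolding} contains the main step, the transport of the unfolding. The two theorems are proved in Section~\ref{sec:proof}.

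\para{Conventions.} Everything is linear over $\C$. A complete local ring is a commutative Noetherian complete local $\C$-algebra with residue field $\C$. Gradings are cohomological $\Z$-gradings, and completions are taken degree by degree. Hochschild cochains and polyvector fields carry their total degree, so Maurer--Cartan elements have degree $2$. Signs are as in~\cite{CR}. For a $c$-tuple $F$ of power series in $x$, possibly with parameters, $\partial F$ is the $c\times n$ matrix of $x$-derivatives. We write $\Jac(F)$ for the module spanned by its columns and $\Min(F)$ for its ideal of $c\times c$ minors.

\section{A dg model for the singularity category}\label{sec:model}

In this section, $R=S/(f_1,\dots,f_c)$ is a singular complete intersection. We characterize $\cS_0(R)$ intrinsically and give a model for it. The model is a form of the description by graded matrix factorizations in~\cite{BW}.

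\para{Objects supported at the closed point.} Since $R$ is Gorenstein, morphism spaces in the homotopy category of $\cS(R)$ are finitely generated $R$-modules~\cite{Buc}.

\begin{Lemma}\label{lem:intrinsic}
An object $M$ of $\cS(R)$ lies in $\cS_0(R)$ if and only if $\dim_\C\Hom(M,M)<\infty$.
\end{Lemma}

\begin{proof}
The modules $\Hom(\kk,\kk[m])$ are killed by $\m$, which gives one direction. Conversely, if $\Hom(M,M)$ is finite dimensional, then $x_1^r,\dots,x_n^r$ act by zero on $M$ for some $r$. Hence $M$ is a summand of $M\otimes\Kos(x_1^r,\dots,x_n^r)$. The latter is a summand of a bounded complex with cohomology of finite length, so it lies in $\cS_0(R)$.
\end{proof}

\para{Functions on the punctured cone.} Let $\C[u]=\C[u_1,\dots,u_c]$ with $\deg u_j=2$. Let $(\Omega,\delta)$ be the algebra of polynomial differential forms on $\{\lambda_1+\dots+\lambda_c=1\}$. For $a\in\Z^c$, let $\Omega_a\subset\Omega$ consist of the forms that restrict to zero on $\{\lambda_j=0\}$ whenever $a_j<0$. Put
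\[ J=\bigoplus_{a\in\Z^c}\Omega_a\,u^a\ \subset\ \Omega[u_1^{\pm1},\dots,u_c^{\pm1}].\]
This is a commutative dg algebra containing $\C[u]$ and stable under the $\partial/\partial u_j$. It is the Thom--Sullivan model of the \v Cech complex of $\mathbb A^c\setminus\{0\}$. Thus it is a bounded complex of flat $\C[u]$-modules, $J\otimes_{\C[u]}J\simeq J$, and
\begin{equation}\label{eq:HJ}
H(J)=\C[u]\ \oplus\ (u_1\cdots u_c)^{-1}\C[u_1^{-1},\dots,u_c^{-1}],
\end{equation}
with the second summand in form degree $c-1$. The part of $J$ of weight $\sum a_j=r$ computes $R\Gamma(\PP^{c-1},\mathcal O(r))$. For $c=1$ we have $J=\C[u^{\pm1}]$. Set $O=J[[x]]$.

\para{The Koszul factorization.} Put $W_f=\sum_ju_jf_j$ and write $f_j=\sum_if_{ji}x_i$ with $f_{ji}\in\m$. Let $V=\bigwedge(\xi_1,\dots,\xi_n)$ with $\deg\xi_i=-1$. On $K=S[u]\otimes V$ consider
\[ d_K=\sum_ix_i\frac{\partial}{\partial\xi_i}+\sum_{i,j}u_jf_{ji}\,\xi_i,\qquad d_K^2=W_f .\]
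We obtain dg algebras
\[ B=\big(S[u]\otimes\End V,\ [d_K,-]\big)\ \subset\ A=A_f=\big(O\otimes\End V,\ \delta+[d_K,-]\big).\]
In each degree only finitely many weights in $u$ occur. Filtering by this weight, we see that $B\otimes_{\C[u]}J\to A$ is a quasi-isomorphism. We also see that $\dim H^m(A)$ is finite and bounded by a polynomial in $|m|$.

\begin{Proposition}\label{prop:model}
The dg category $\cS_0(R)$ is Morita equivalent to $A_f$.
\end{Proposition}

\begin{proof}
Let $\Gamma$ be the graded dual of $\C[u]$. Then $X=K\otimes_{S[u]}(R\otimes\Gamma)$ is Tate's resolution of $\kk$ over $R$~\cite{Tat}, and $B$ acts on it. The composite
\[ B\to\End_R(X)\xrightarrow{\ \simeq\ }\Hom_R(X,\kk)=V^*\otimes\C[u]\]
is a quasi-isomorphism, again by the weight filtration. So $\Perf(B)$ is equivalent to $\thick(\kk)\subset D^b(\operatorname{mod}R)$. Under this equivalence the Koszul complex of $u_1,\dots,u_c$ on $B$ corresponds to a shift of $\Kos_R(x)=R\otimes V\subset X$.

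The functor $-\otimes_{\C[u]}J$ on $D(B)$ is the localization away from that compact object. By~\cite{Nee}, the dg quotient $\thick(\kk)/\thick(\Kos_R(x))$ is therefore Morita equivalent to $B\otimes_{\C[u]}J\simeq A$. Finally, a morphism from a perfect complex $Q$ to an object of $\thick(\kk)$ factors through $Q\otimes\Kos_R(x_1^r,\dots,x_n^r)$ for large $r$. Hence this quotient embeds fully faithfully in $\cS(R)$.
\end{proof}

\para{Two first invariants.} We can already detect the complete intersection property and, for hypersurfaces, the parity of the dimension.

\begin{Lemma}\label{lem:ci}
Let $R'$ be a complete local ring with $\cS(R')$ Morita equivalent to $\cS(R)$. Then $R'$ is a singular complete intersection.
\end{Lemma}

\begin{proof}
The ring $R'$ is singular, since $\cS(R')\neq0$. The morphisms $\kk\to\kk[m]$ in $\cS(R')$ form the stable cohomology $\widehat{\Ext}{}^m_{R'}(\kk,\kk)$, which is the colimit of the stable morphism spaces between the $(i+m)$-th and the $i$-th syzygies of $\kk$; see~\cite[1.4]{AV}. These spaces have finite length, so the colimit has at most countable dimension.

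A finitely generated $R$-module of countable dimension over $\C$ has finite length, because a complete local domain of positive dimension contains $\C[[z]]$. By Lemma~\ref{lem:intrinsic}, the image of $\kk$ in $\cS(R)$ lies in $\cS_0(R)$. By Proposition~\ref{prop:model}, the dimensions of $\widehat{\Ext}{}^m_{R'}(\kk,\kk)$ then grow at most polynomially. For a singular local ring, $\Ext^m(\kk,\kk)$ injects into stable cohomology~\cite{Mar,AV}. So the Betti numbers of $\kk$ over $R'$ grow at most polynomially, and $R'$ is a complete intersection by Gulliksen's theorem~\cite{Gul}.
\end{proof}

\begin{Lemma}\label{lem:parity}
Let $f$ and $g$ define singular hypersurfaces in $n$ and $n'$ variables. If $A_f$ and $A_g$ are Morita equivalent, then $n\equiv n'\pmod 2$.
\end{Lemma}

\begin{proof}
Here $A=S[u^{\pm1}]\otimes\End V$ has cohomology of finite length in each degree. Tensoring with the stable Koszul complex of $\m$ gives an isomorphism $A\cong A\otimes_SH^n_\m(S)[-n]$ in the derived category of bimodules. The supertrace, the residue and the coefficient of $u^0$ define a bimodule map from $A\otimes_SH^n_\m(S)$ to the graded dual $A^\vee$. It is a quasi-isomorphism by Matlis duality. Thus $A^\vee\cong A[n]$.

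A Morita equivalence preserves the diagonal bimodule and its dual. So $A[n]\cong A[n']$, and $HH^{n-n'}(A)$ contains an invertible element. A non-zero graded commutative $\C$-algebra has no invertible element of odd degree.
\end{proof}

\section{Kontsevich's formality and Hochschild cochains}\label{sec:formality}

In this section, we show that a Morita equivalence between $A_f$ and $A_g$ allows us to transport Maurer--Cartan polyvector fields, keeping track of their cohomology rings. Throughout, $t=(t_1,\dots,t_N)$ are formal parameters of degree zero.

\para{Twisted cohomology.} A \emph{brace algebra} is a homotopy G-algebra in the sense of~\cite{GV}: a dg algebra $(\cB,d,\cup)$ with brace operations satisfying the identities of a Hochschild cochain complex. Morphisms are strict. A Maurer--Cartan element $\gamma\in(t)\cB^2[[t]]$ twists the differential to $d+[\gamma,-]$ and the product to $a\cup b\pm\gamma\{a,b\}$; see~\cite[Section 1]{CR}. We write $\mathcal H(\gamma)$ for the resulting graded cohomology algebra over $\C[[t]]$, \emph{together with} its Kodaira--Spencer classes
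\[ [\partial\gamma/\partial t_a]\in\mathcal H^2(\gamma),\qquad 1\leq a\leq N.\]
Isomorphisms $\mathcal H(\gamma)\cong\mathcal H(\gamma')$ are always required to preserve these classes. The same notation applies to dg Gerstenhaber algebras, where the product is not twisted.

\begin{Lemma}\label{lem:transport}
Gauge equivalent Maurer--Cartan elements have isomorphic $\mathcal H$. If $\rho:\cB\to\cB'$ is a quasi-isomorphism of brace algebras, then $\mathcal H(\gamma)\cong\mathcal H(\rho\gamma)$, and every Maurer--Cartan element of $\cB'$ is gauge equivalent to some $\rho\gamma$.
\end{Lemma}

\begin{proof}
The map $\rho$ respects the twisted structures and the Kodaira--Spencer cocycles. It remains a quasi-isomorphism after twisting, by the $t$-adic filtration. The last assertion is the usual invariance of the deformation functor~\cite[Section 4.4]{Kon}. For the first assertion, consider the Maurer--Cartan element $\exp(s\lambda)\cdot\gamma$ of $\cB\otimes\C[s,ds]$, and apply what we have just proved to the evaluations at $s=0$ and $s=1$. This argument also covers dg Gerstenhaber algebras.
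\end{proof}

We shall use Keller's theorem~\cite{Kel}: if $A$ and $A'$ are Morita equivalent dg algebras, then there is a brace algebra with quasi-isomorphisms to both Hochschild complexes $C(A)$ and $C(A')$. It is the Hochschild complex of the two-object dg category built from a Morita bimodule.

\para{The formality morphism.} The algebra $O$ has the commuting derivations $\theta_i=\partial/\partial x_i$ and $\eta_j=\partial/\partial u_j$. As polyvector fields they are odd, of degrees $1$ and $-1$. Consider the dg Gerstenhaber algebra
\[ T_f=\big(O[\theta_1,\dots,\theta_n,\eta_1,\dots,\eta_c],\ d_f=\delta+[W_f,-]\big).\]
We identify its Maurer--Cartan elements with the solutions $\Pi\in T_f^2[[t]]$ of
\[ \delta\Pi+\tfrac12[\Pi,\Pi]=0,\qquad \Pi\equiv W_f\bmod (t).\]
Let $D_f$ be the \emph{direct sum}, over $p\geq0$, of the spaces of $p$-linear polydifferential operators in these derivations with coefficients in $O$. It is a brace algebra with the usual cup product and the differential $\delta+[\mu+W_f,-]$, where $\mu$ is the multiplication.

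We recall two results. Kontsevich~\cite{Kon} constructs an $L_\infty$-morphism $\cU$ from polyvector fields to polydifferential operators on affine space, with $\cU_1$ the Hochschild--Kostant--Rosenberg map. For a Maurer--Cartan element $\Pi$, the tangent map
\begin{equation}\label{eq:tangent}
 \alpha\mapsto\sum_{l\geq0}\frac1{l!}\,\cU_{l+1}(\Pi,\dots,\Pi,\alpha)
\end{equation}
takes the wedge product to the twisted cup product, up to an explicit homotopy. This second result is due to Kontsevich~\cite[Section 8]{Kon} and Manchon--Torossian~\cite{MT}. It is proved in~\cite[Section 4]{CR} for Maurer--Cartan elements of arbitrary polyvector degree, with coefficients in a commutative dg algebra.

Both $\cU$ and the homotopy are sums over graphs, and the statements follow from relations among the weights of the graphs. They therefore apply to any commutative dg algebra with finitely many commuting even derivations, such as $O$, whenever the series make sense. All the operators contract indices, so they respect our grading. The series do make sense: inserting the function $W_f$ lowers the arity by two, so only finitely many terms are non-zero modulo any power of $(t)$.\footnote{One can also reduce to a pronilpotent Maurer--Cartan element, as in~\cite{CR}. If $\Pi_p$ is the component of polyvector degree $p$, replace $\Pi$ by $\sum_p\hbar^{1-p}\Pi_p(\hbar^{n+c}t)$ and put $\hbar=1$ at the end.}

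\begin{Proposition}\label{prop:formality}
Twisting $\cU$ by $W_f$ gives an $L_\infty$ quasi-isomorphism $T_f\to D_f$ with first component $\cU_1$. It induces a bijection on gauge classes of Maurer--Cartan elements, and $\mathcal H(\Pi)\cong\mathcal H(\cU_*\Pi)$.
\end{Proposition}

\begin{proof}
For reasons of arity, $\cU_l(W_f,\dots,W_f)=0$ for $l\geq2$, so $\cU_*W_f=W_f$. If $\alpha$ is a $p$-vector and $l\geq1$, then $\cU_{l+1}(W_f,\dots,W_f,\alpha)=0$ as well. Indeed, a contributing graph would have $p$ edges leaving the vertex $\alpha$, with distinct endpoints among only $l+(p-2l)$ other vertices. So the first component of the twisted morphism is $\cU_1$.

Filter $T_f$ by polyvector degree $\leq p$. Filter $D_f$ by the operators of arity $<p$ together with the $[\mu,-]$-closed operators of arity $p$. These filtrations are increasing and exhaustive, and $[W_f,-]$ lowers them. On the graded pieces, $\cU_1$ is a quasi-isomorphism by the Hochschild--Kostant--Rosenberg theorem. Hence it is a quasi-isomorphism, and the bijection follows from~\cite[Section 4.4]{Kon}.

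The map~\eqref{eq:tangent} is a quasi-isomorphism because it is one modulo $(t)$. It is multiplicative on cohomology, and it sends $\partial\Pi/\partial t_a$ to $\partial(\cU_*\Pi)/\partial t_a$.
\end{proof}

\para{Comparison with the Hochschild complex.} An operator $\phi\in D_f$ of arity $p$ gives a cochain of $A=O\otimes\End V$ by
\[ \phi^\sharp(o_1e_1,\dots,o_pe_p)=\pm\,\phi(o_1,\dots,o_p)\,e_1\cdots e_p .\]
The map $\phi\mapsto\phi^\sharp$ preserves braces. View $d_K$ as a $0$-cochain. Inserting a $0$-cochain is a derivation of all the braces, so
\[ \rho(\phi)=\exp(\pm\ad d_K)\,\phi^\sharp\]
also preserves braces; the sum is finite. This is the change of connection used in~\cite{Seg,PP}. Since $d_K^2=W_f$, for the appropriate sign $\rho$ sends $\mu+W_f$ to the sum of the product of $A$ and $[d_K,-]$. (The opposite sign convention for curvature would only replace $f$ by $-f$.) Moreover $\rho$ commutes with $\delta$. So $\rho:D_f\to C(A)$ is a morphism of brace algebras.

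\begin{Proposition}\label{prop:rho}
The morphism $\rho$ is a quasi-isomorphism.
\end{Proposition}

\begin{proof}
As $J\otimes_{\C[u]}J\simeq J$, we have $A\otimes^L_BA\simeq A$. Hence the restriction $C(A)\to C(B,A)$ is a quasi-isomorphism. It suffices to treat the composite
\[ \chi:T_f\xrightarrow{\ \cU_1\ }D_f\xrightarrow{\ \rho\ }C(A)\longrightarrow C(B,A).\]
This map is $O$-linear. It is the inverse limit of maps of surjective towers $T_f/\m^rT_f\to C(B,A/\m^rA)$. The kernels of the transition maps are finite sums of copies of the terms with $r=1$. So we only need to consider
\[ \bar\chi:\big(J[\theta,\eta],\delta\big)\longrightarrow C(B,J\otimes\End V).\]

We first bound the cohomology of the target. Let $K_0=K/\m K=\C[u]\otimes V$, a $B$-module with zero differential, and let $K_1=J\otimes V$. Then $J\otimes\End V=\Hom_{\C[u]}(K_0,K_1)$. Since $K_0$ is free over $\C[u]$, this bimodule is resolved by the Koszul complex of the commuting operators $[u_j,-]$ on $\Hom_\C(K_0,K_1)$. The map $B\to K_0$, $b\mapsto b(\xi_1\cdots\xi_n)$, is a quasi-isomorphism of degree $-n$: after filtering by the weight in $u$, it sends the basis of $\Ext_S(\kk,\kk)$ given by the products of the $\partial/\partial\xi_i$ to a basis of $V$. Therefore
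\[ C\big(B,\Hom_\C(K_0,K_1)\big)\simeq\RHom_B(K_0,K_1)\simeq K_1[-n].\]
As graded spaces $V[-n]\cong\bigwedge(\theta)$, and the Koszul complex contributes a factor $\bigwedge(\eta)$. So in each degree the cohomology of the target has dimension at most that of $H(J)[\theta,\eta]$, which is finite.

It remains to prove that $\bar\chi$ is injective on cohomology. Restrict cochains to the central subalgebra $\C[u]\subset B$. We have
\[ HH\big(\C[u],J\otimes\End V\big)=H(J)\otimes\End V\otimes\textstyle\bigwedge(\eta).\]
Since $\partial d_K/\partial u_j\equiv0\bmod\m$, the element $\eta_j$ maps to $\eta_j$. The element $\theta_i$ maps, up to sign, to the $0$-cochain
\[ e_i=\frac{\partial d_K}{\partial x_i}\Big|_{x=0}\in\C[u]\otimes\End V,\qquad e_i\equiv\frac{\partial}{\partial\xi_i}\bmod (u).\]
The map $\cU_1$ is given by antisymmetrized cup products, and all the later maps preserve cup products. Hence, for $a\in H(J)$, the class $a\,\theta_\alpha\eta_\beta$ maps to $\pm a\,e_\alpha\eta_\beta$, where $e_\alpha$ is the antisymmetrized product of the $e_i$ with $i\in\alpha$. The $e_\alpha$ are linearly independent modulo $(u)$, so they extend to a homogeneous $\C[u]$-basis of $\C[u]\otimes\End V$. This proves injectivity.
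\end{proof}

Keller's theorem, Lemma~\ref{lem:transport} and Propositions~\ref{prop:formality} and~\ref{prop:rho} give the following.

\begin{Corollary}\label{cor:transport}
If $A_f$ and $A_g$ are Morita equivalent, then for every Maurer--Cartan element $\Pi'$ of $T_g$ there is a Maurer--Cartan element $\Pi$ of $T_f$ with $\mathcal H(\Pi')\cong\mathcal H(\Pi)$.
\end{Corollary}

\section{Unfoldings and their critical algebras}\label{sec:unfolding}

In this section, we apply Corollary~\ref{cor:transport} to the unfolding $G$ of the introduction and remove the higher polyvector fields from the result.

\para{The critical algebra.} Put $\Lambda=\C[[x,t]]$ and $P=T_f[[t]]$. An \emph{unfolding} of $f$ is a tuple $F\in\Lambda^c$ with $F(x,0)=f$. Then $W_F=\sum u_jF_j$ is a Maurer--Cartan element, with twisted differential $d_F=\delta+[W_F,-]$ on $P$. Define the \emph{critical algebra}
\[ E_F=\Lambda[u]\Big/\Big(F_1,\dots,F_c,\ \frac{\partial W_F}{\partial x_1},\dots,\frac{\partial W_F}{\partial x_n},\ \Min(F)\Big),\qquad \Sigma_F=\Proj E_F\subset\PP^{c-1}_\Lambda .\]
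By Cramer's rule, the relations $\Min(F)$ follow from the others in positive degrees. In particular $\Sigma_F$ is cut out by the first $n+c$ equations. We allow $N=0$, in which case $F=f$.

We use two further gradings on $P$. Let $\ell$ be $1$ on the $u_j$ and the $\theta_i$, and $0$ on the $\eta_j$, on $\Lambda$ and on $\Omega$. Let $\omega$ be the polyvector degree minus the form degree. Then
\[ \deg=2\ell-\omega,\]
and $\omega$ takes only finitely many values. The bracket lowers both $\ell$ and $\omega$ by one. The differential $d_F$ preserves $\ell$ and lowers $\omega$ by one.

\begin{Lemma}\label{lem:koszul}
Let $H^m_\omega$ denote the part of $H^m(P,d_F)$ with a given value of $\omega$.
\begin{itemize}
\item[(a)] $H^m_\omega=0$ if $m\geq-1$ and $\omega<0$.
\item[(b)] The inclusion $\Lambda[u]\subset P$ induces an isomorphism $E_F\cong\bigoplus_{m\geq0}H^m_0$.
\item[(c)] If $\dim\Sigma_F\leq N-1$, then $H^m_\omega=0$ for all $m$ and all $\omega>0$.
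\end{itemize}
\end{Lemma}

\begin{proof}
The part of $P$ with a given $\ell$ computes the hypercohomology of $\mathcal K(\ell)$. Here $\mathcal K$ is the Koszul complex on $\PP^{c-1}_\Lambda$ of the map $\mathcal O(-1)^n\oplus\mathcal O^c\to\mathcal O$ defining $\Sigma_F$, and $\omega$ is the homological degree.

Take cohomology with respect to $\delta$ first. The first summand of~\eqref{eq:HJ} contributes $\Lambda[u][\theta,\eta]$, on which $\omega\geq0$. The second contributes monomials $u^a\theta_\alpha\eta_\beta$ with all $a_j<0$. For these,
\[ \ell\leq|\alpha|-c,\qquad \omega=|\alpha|+|\beta|-(c-1)\geq\ell+1,\qquad\text{so}\qquad \deg\leq\omega-2 .\]
This proves (a).

It also shows that, for $m\geq0$, the space $H^m_0$ is the quotient of the degree $m$ part of $\Lambda[u]$ by the images of the terms of degree $m-1$ with $\omega=1$. The terms in $\Lambda[u]\theta_i$ and $\Lambda[u]\eta_j$ give the relations $\partial W_F/\partial x_i$ and $F_j$. The only other terms occur for $m=0$; they are the $\Lambda$-multiples of $(u_1\cdots u_c)^{-1}\theta_\alpha$ with $|\alpha|=c$. The map on these is the first differential of the Eagon--Northcott complex of $\partial F$, in its standard construction as the direct image of a Koszul complex~\cite[Appendix B.2]{Laz}. Its image is $\Min(F)$. This proves (b).

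The scheme $\PP^{c-1}_\Lambda$ is regular, of dimension $n+N+c-1$ at each closed point. Under the hypothesis of (c), the $n+c$ equations of $\Sigma_F$ therefore form a regular sequence, and $\mathcal K$ resolves $\mathcal O_{\Sigma_F}$. Its hypercohomology is then concentrated in $\omega\leq0$.
\end{proof}

\para{A normal form.} Elements of degree $2$ have even $\omega$. The next lemma says that the components with $\omega\leq0$ can be replaced by an unfolding.

\begin{Lemma}\label{lem:normal}
Every Maurer--Cartan element of $T_f$ is gauge equivalent to one of the form $\Pi=W_F+\Pi_+$, where $F$ is an unfolding of $f$ and all components of $\Pi_+$ have $\omega\geq2$.
\end{Lemma}

\begin{proof}
Let $\Pi^{(r)}$ be the part of degree $r$ in $t$, and suppose that $\Pi^{(1)},\dots,\Pi^{(r-1)}$ have the required shape. The Maurer--Cartan equation gives
\[ d_f\Pi^{(r)}=-\tfrac12\sum_{0<i<r}[\Pi^{(i)},\Pi^{(r-i)}].\]
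Elements of $\Lambda[u]$ commute, so the right hand side has $\omega\geq1$. Hence the components of $\Pi^{(r)}$ with $\omega\leq0$ are $d_f$-closed. By Lemma~\ref{lem:koszul}(a) and (b) for $N=0$, their sum has the form $\sum u_j\varphi_j+d_f\lambda$, with $\varphi_j\in\Lambda$ and $\lambda\in P^1$ homogeneous of degree $r$ in $t$. The gauge transformation $\exp(\lambda)$ removes $d_f\lambda$ and does not change the lower orders. The process converges $t$-adically.
\end{proof}

Let $\Pi$ be in this normal form. Its twisted differential is $d_F+[\Pi_+,-]$, and the second term strictly raises $\ell$. The decreasing filtration by $\ell$ is multiplicative, and finite in each degree. It gives a spectral sequence converging to $\mathcal H(\Pi)$, with first page $H(P,d_F)$.

By Lemma~\ref{lem:koszul}(a), in each degree $m\geq-1$ the first page vanishes for $\ell<m/2$. So a class of degree $2r\geq0$ is represented by a cocycle with $\ell\geq r$, and no differential hits the term of degree $2r$ with $\ell=r$. Taking the component with $\ell=r$ thus defines a homomorphism of graded $\C[[t]]$-algebras
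\begin{equation}\label{eq:edge}
 e:\bigoplus_{r\geq0}\mathcal H^{2r}(\Pi)\longrightarrow E_F,\qquad e\Big[\frac{\partial\Pi}{\partial t_a}\Big]=\frac{\partial W_F}{\partial t_a}.
\end{equation}
Modulo $(t)$ we have $\Pi=W_f$, and $e$ is compatible with the surjection $H^{\geq0}(T_f)\to E_f=E_F/(t)$ onto the part with $\omega=0$. If $\dim\Sigma_F\leq N-1$, then by Lemma~\ref{lem:koszul} the first page equals $E_F$ in non-negative degrees. In that case $e$ is an isomorphism.

\para{Transport of the unfolding.} Let $R'=S'/(g_1,\dots,g_{c'})$ be a second singular complete intersection, with $S'=\C[[y_1,\dots,y_{n'}]]$. From now on $N=c'(n'+1)$, the parameters are $t_{ij}$ for $0\leq i\leq n'$ and $1\leq j\leq c'$, and
\[ G_j=g_j(y)+t_{0j}+\sum_{i=1}^{n'}t_{ij}\,y_i .\]

\begin{Proposition}\label{prop:key}
Suppose that $A_f$ and $A_g$ are Morita equivalent. Then there are an unfolding $F$ of $f$ and an isomorphism of graded $\C[[t]]$-algebras $\sigma:E_G\to E_F$ such that
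\[ \sigma\Big(\frac{\partial W_G}{\partial t_{ij}}\Big)=\frac{\partial W_F}{\partial t_{ij}}\qquad\text{for all }i,j.\]
\end{Proposition}

\begin{proof}
The equations of $\Sigma_G$ are $G_j=0$ and $\sum_ju_j(\partial_ig_j+t_{ij})=0$. On the chart $u_k\neq0$ their differentials are independent, as one sees by differentiating with respect to the $t_{0j}$ and the $t_{ik}$. So $\dim\Sigma_G=N-1$, and Lemma~\ref{lem:koszul} gives $\mathcal H^{\geq0}(W_G)=E_G$.

By Corollary~\ref{cor:transport} and Lemma~\ref{lem:normal}, there is a Maurer--Cartan element $\Pi=W_F+\Pi_+$ of $T_f$ in normal form with $\mathcal H(W_G)\cong\mathcal H(\Pi)$. We use this to identify $\mathcal H^{\geq0}(\Pi)$ with $E_G$. Then~\eqref{eq:edge} becomes a homomorphism $\sigma:E_G\to E_F$ with the stated effect on the Kodaira--Spencer classes. It remains to show that $\dim\Sigma_F\leq N-1$.

Number the parameters $t_1,\dots,t_N$, give $P$ the differential $\delta+[\Pi,-]$, and put $P_a=P/(t_1,\dots,t_a)$. There are short exact sequences of dg $P$-modules
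\[ 0\to P_a\xrightarrow{\ t_{a+1}\ }P_a\to P_{a+1}\to0 .\]
So $H^{\geq0}(P_{a+1})$ is an extension of a submodule of $H^{\geq1}(P_a)$ by a quotient of $H^{\geq0}(P_a)$. The ring $H^{\geq0}(P_0)=E_G$ is Noetherian. By induction, $H^{\geq0}(P_N)=H^{\geq0}(T_f)$ is a finitely generated $E_G$-module. Hence so is its quotient $E_F/(t)$.

In each degree, $E_G$ is $t$-adically complete and $E_F$ is $t$-adically separated. Lifts of homogeneous generators of $E_F/(t)$ therefore generate $E_F$ over $E_G$. So $\sigma$ induces a finite morphism $\Sigma_F\to\Sigma_G$, and $\dim\Sigma_F\leq\dim\Sigma_G=N-1$.
\end{proof}

\section{Reconstruction of the singularity}\label{sec:proof}

In this section, we recover the singularity from the isomorphism $\sigma$. We write $a\sim b$ if two power series, or two tuples of power series, differ by a formal change of coordinates. We write $q_r$ for a sum of $r$ squares of new variables.

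\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Proposition~\ref{prop:model}, the dg algebras $A_f$ and $A_g$ are Morita equivalent. Let $F$ and $\sigma$ be as in Proposition~\ref{prop:key}.

The degree $2$ part of $E_G$ is minimally generated over the degree $0$ part by the $c'$ elements $u_j=\partial W_G/\partial t_{0j}$. That of $E_F$ is minimally generated by $u_1,\dots,u_c$. Hence $c=c'$, and the matrix $(\partial F_k/\partial t_{0j})$ is invertible at the origin. Write $t_0=(t_{0j})_j$ and $t'=(t_{ij})_{i\geq1}$. By the implicit function theorem,
\[ F=M\cdot\big(t_0+h(x,t')\big),\qquad M\in GL_c(\Lambda),\quad h\in\C[[x,t']]^c .\]
The substitution $u\mapsto M^Tu$ identifies $E_F$ with $E_{t_0+h}$. It also identifies the Kodaira--Spencer classes, because the derivatives of $M$ are multiplied by $t_0+h$, which vanishes in these algebras. So we may assume that
\begin{equation}\label{eq:prepared}
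 F=t_0+h(x,t'),\qquad\sigma(u_j)=u_j .
\end{equation}
This replaces $f$ by $h_0=h(x,0)$, which generates the same ideal of $S$.

If $c\geq2$, then Proposition~\ref{prop:higher} below gives $R\cong R'$. If $c=1$, we may assume by Proposition~\ref{prop:hyp} below that $g\sim h_0+q_{n'-n}$ or $h_0\sim g+q_{n-n'}$. The number $n-n'$ is even by Lemma~\ref{lem:parity}, so $R$ and $R'$ are Kn\"orrer equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Kn\"orrer's equivalence~\cite{Kno} is given by a dg functor between categories of matrix factorizations, and these enhance the singularity categories; see~\cite{Kal}. This proves sufficiency. Conversely, if $\cS(R)$ and $\cS(R')$ are Morita equivalent, then $R'$ is a singular complete intersection by Lemma~\ref{lem:ci}. By Lemma~\ref{lem:intrinsic} the equivalence identifies $\cS_0(R)$ with $\cS_0(R')$. Now apply Theorem~\ref{thm:local}.
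\end{proof}

We now prove the two propositions used above.

\para{Two lemmas from singularity theory.} Both are classical for isolated singularities, and the first is the homotopy method of~\cite{MY,GH}. We include proofs, since we need them with no finiteness hypothesis.

\begin{Lemma}\label{lem:mather}
Let $a,b\in S^c$. If $\Jac(a)=\Jac(b)$ and $b-a\in\m\cdot\Jac(a)$, then $a\sim b$.
\end{Lemma}

\begin{proof}
Over a local ring, two generating $n$-tuples of the same module differ by an invertible matrix. So $\partial b=\partial a\cdot L$ with $L\in GL_n(S)$. Also $b-a=\partial a\cdot v$ with $v\in\m S^n$.

Put $a_s=a+s(b-a)$, so that $\partial a_s=\partial a\cdot(1-s+sL)$. The last matrix is invertible for all but finitely many $s\in\C$, and in particular for $s=0,1$. Choose a smooth path from $0$ to $1$ along which it is invertible, and regard $v_s=(1-s+sL)^{-1}v$ as a derivation of $S$. It preserves $\m$, and $v_s(a_s)=b-a$. On each $S/\m^r$, solve the linear differential equation $d\psi_s/ds=-\psi_s\circ v_s$ along the path, with $\psi_0=\mathrm{id}$. This gives automorphisms $\psi_s$ of $S$ such that $\psi_s(a_s)$ is constant. Thus $\psi_1(b)=a$.
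\end{proof}

\begin{Lemma}\label{lem:cancel}
Let $a$ and $b$ be power series with no terms of degree $\leq2$. If $a+q_r\sim b+q_{r'}$, then $r=r'$ and $a\sim b$.
\end{Lemma}

\begin{proof}
Write $a(x)+\sum v_i^2=b(X)+\sum Y_i^2$, where $(X,Y)$ is a second coordinate system on the space with coordinates $(x,v)$. Comparing Jacobian ideals gives
\[ \big(\Jac(a),v\big)=\big(\Jac(b)(X),Y\big).\]
So the linear parts of the $Y_i$ span the same space as the $v_i$. Hence $r=r'$, the series $X(x,0)$ form a coordinate system, and $Y_i(x,0)\in\Jac(a)$. Therefore $b\sim\tilde a:=b(X(x,0))$, and $\tilde a-a\in\Jac(a)^2$. As $\Jac(a)\subset\m^2$, both $\tilde a-a$ and its partial derivatives lie in $\m\cdot\Jac(a)$. By Nakayama's lemma $\Jac(\tilde a)=\Jac(a)$, and Lemma~\ref{lem:mather} applies.
\end{proof}

\para{Codimension at least two.} In this case it is enough to restrict $\sigma$ to $t'=0$.

\begin{Proposition}\label{prop:higher}
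Assume~\eqref{eq:prepared} and $c\geq2$. Then $n=n'$ and $g\sim h_0$.
\end{Proposition}

\begin{proof}
Reduce $\sigma$ modulo $t'$ and eliminate $t_0$. In degrees $0$ and $2$ we obtain isomorphisms
\[ \sigma_0:S'/\Min(g)\to S/\Min(h_0),\qquad\sigma_2:S'^{\,c}/\Jac(g)\to S^c/\Jac(h_0).\]
The map $\sigma_2$ is $\sigma_0$-semilinear and preserves the standard basis vectors. The parameter $t_{0j}$ acts as $-g_j$ on the left and as $-h_{0,j}$ on the right, so $\sigma_0(g_j)=h_{0,j}$.

Since $c\geq2$, both ideals of minors lie in the square of the maximal ideal. Hence $n=n'$, and $\sigma_0$ lifts to an isomorphism $\varphi:S'\to S$. The map $\sigma_2$ is induced by $\varphi$ in each component. Together with the chain rule, this gives $\Jac(\varphi g)=\varphi\Jac(g)=\Jac(h_0)$. By Cramer's rule,
\[ \varphi g-h_0\in\Min(h_0)\,S^c\subset\m^{c-1}\Jac(h_0)\subset\m\cdot\Jac(h_0).\]
Lemma~\ref{lem:mather} finishes the proof.
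\end{proof}

\para{Hypersurfaces.} For $c=1$ the argument above would only give an isomorphism of Milnor algebras compatible with the functions, which does not suffice for non-isolated singularities. We use the remaining Kodaira--Spencer classes and a Legendre transform. Write $t_i$ for $t_{i1}$.

\begin{Proposition}\label{prop:hyp}
Assume~\eqref{eq:prepared} and $c=1$. Then $g\sim h_0+q_{n'-n}$ if $n\leq n'$, and $h_0\sim g+q_{n-n'}$ if $n\geq n'$.
\end{Proposition}

\begin{proof}
Both critical algebras are polynomial rings in $u$ over their degree zero parts. For $E_G$ that part is $\C[[y,t']]/(\partial_ig+t_i)=\C[[y]]$. So $\sigma$ gives an isomorphism
\[ \sigma_0:\C[[y]]\to\C[[x,t']]\Big/\Big(\frac{\partial h}{\partial x_1},\dots,\frac{\partial h}{\partial x_n}\Big),\qquad\sigma_0(\partial_ig)=-t_i,\qquad\sigma_0(y_i)=\frac{\partial h}{\partial t_i}.\]
The last equality comes from $\partial W_G/\partial t_i=uy_i$ and $\sigma(u)=u$. It follows that the partial derivatives of $h$ generate the maximal ideal of $\C[[x,t']]$. In other words, $h$ has a non-degenerate critical point at the origin.

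Introduce variables $z_1,\dots,z_{n'}$ and put
\[ \Psi(x,t',z)=h(x,t')-\sum_it_iz_i .\]
Let $x(y)=\sigma_0^{-1}(x)$ and $t'(y)=\sigma_0^{-1}(t')=-\nabla g(y)$. At the point $(x(z),t'(z))$ we have $\partial h/\partial x_k=0$ and $\partial h/\partial t_i=z_i$. So this point is the critical point of $\Psi$ as a function of $(x,t')$ with parameter $z$. The critical value $\Psi(x(z),t'(z),z)$ vanishes at $z=0$ and has gradient $-t'(z)=\nabla g(z)$, so it equals $g(z)$. The Morse lemma with parameters gives
\[ \Psi\sim g+q_{n+n'}.\]

On the other hand, write $h=h_0+\sum t_ih_i(x,t')$, where $h_i(0)=0$. Then $\Psi=h_0+\sum t_i(h_i-z_i)$. Taking the $h_i-z_i$ as new coordinates in place of the $z_i$, we find
\[ \Psi\sim h_0+q_{2n'}.\]
By the splitting lemma, $h_0\sim a+q_r$ and $g\sim b+q_{r'}$, where $a$ and $b$ have no terms of degree $\leq2$. Lemma~\ref{lem:cancel} now gives $a\sim b$ and $r'-r=n'-n$, which is the assertion.
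\end{proof}

\end{document}
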